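\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HOM}{\operatorname{\mathbf{Hom}}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Inscribed Rectangles in Porous Jordan Curves with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every porous Jordan curve in the plane inscribes rectangles with a dense set of aspect ratios. Nothing is assumed about the variation of the curve or about its spirals, and the area integral along it need not exist. We then draw two consequences: a porous Jordan curve inscribes a square after an arbitrarily small linear distortion, and a Jordan curve which omits an interval of aspect ratios has area zero and Assouad dimension two.\\
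\\
\textbf{Keywords }Rectangular Peg Problem $\cdot$ Jordan Curves $\cdot$ Porous Sets $\cdot$ Winding Numbers $\cdot$ Floer Barcodes\\
\textbf{Mathematics Subject Classification (2020) }53D40 $\cdot$ 53A04 $\cdot$ 28A75
\end{abstract}

\section{Introduction}

To transfer a theorem from smooth Jordan curves to rough ones, one needs an approximation under which the relevant quantities converge. Boedihardjo and Geng \cite{BG} constructed simple polygonal interpolations of an arbitrary Jordan curve and deduced Green's theorem for curves of finite $p$-variation, $p<2$. Their construction has since been applied to the rectangular peg problem. This asks whether every Jordan curve contains the vertices of a rectangle of each given shape, and it includes Toeplitz's question on squares. Following work of Vaughan and Hugelmeyer \cite{Hu}, Greene and Lobb \cite{GL1} solved the smooth case. In general the rectangles on smooth approximations may shrink to a point, and the known way to prevent this is to control the integral of $y\,dx$ along the curve \cite{Tao,GL2}. Asano and Ike \cite{AI1} obtained all rectangles on curves which are \emph{Liouville regular}, meaning that the primitives of $y\,dx$ converge uniformly along some sequence of smooth Jordan approximations. By way of \cite{BG}, this covers finite $p$-variation with $p<2$ \cite{LP,AI2}. For an arbitrary curve of area $A$ and diameter $2R$, Greene and Lobb \cite{GL3} proved that the angles between the diagonals of inscribed rectangles fill a set of measure at least $A/R^{2}$. Their theorem does not produce a rectangle near a given shape.

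Here we prove that these angles are dense for every porous Jordan curve, that is, whenever each disc contains a disc of comparable size which misses the curve. Porosity is a condition on the curve as a set. It allows infinite $p$-variation for every $p$, and it allows arbitrarily small arcs along which $\int y\,dx$ is arbitrarily large. So Green's theorem is not available as an input.

Our approach is to derive a substitute for it from the absence of rectangles. A spiral can store a large area integral only by making many turns. Using a trace argument for sheaves, we show that if many turns pass between two holes and each is visible to Floer homology, then two of them carry a rectangle. The other turns can be cancelled algebraically. What remains has an integrable winding number, and this prevents the shrinking. The Hamiltonian description of rectangles, the use of the action, and the idea of varying the angle are due to Greene and Lobb \cite{GL2,GL3}. Sheaves were brought to the problem by Asano and Ike \cite{AI1}.

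Two applications are given in Section 3. We stress that the square peg problem itself is not settled here. We obtain a dense set of shapes rather than every shape, and non-porous curves, such as polynomial spirals, are not treated.

Coefficients are in $\mathbb{F}_{2}$ unless stated otherwise.

\section{Inscribed Rectangles in Porous Jordan Curves}

A \emph{$\theta$-rectangle} is a non-degenerate rectangle whose diagonals meet at the angle $\theta\in(0,\pi)$. A curve \emph{inscribes} it if it contains its four vertices.

\begin{defn}
A set $C\subset\C$ is \emph{porous} if there is $\eta>0$ such that every disc of radius $r$ contains a disc of radius $\eta r$ disjoint from $C$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $C$ be a porous Jordan curve. Then the set of $\theta$ for which $C$ inscribes a $\theta$-rectangle is dense in $(0,\pi)$.
\end{thm}

For the rest of this section we suppose that $C$ is porous and inscribes no rectangle with angle in
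\[
I=[\theta-\kappa,\theta+\kappa]\subset(0,\pi).
\]
The contradiction comes from three propositions. Proposition \ref{strands} bounds the number of strands which carry a long bar between two holes. Proposition \ref{green} deduces that, locally, all long bars begin and end at almost the same level. Proposition \ref{exist} finds a long bar which is incompatible with this.

\subsection{Setting and tools}

\textbf{Approximation.} Let $A$ be the area enclosed by $C$, and let $C_{s}$ be the $s$-neighbourhood of $C$. Porosity gives $|C_{s}|=O(s^{\alpha})$ for some $\alpha\in(0,1]$. In particular $C$ has area zero. So, as in \cite{AI1}, $C$ is the image of a round circle $S$ under an area-preserving homeomorphism, which is a uniform limit of Hamiltonian diffeomorphisms $\psi_{n}$ with a common compact support. We write $\gamma=\gamma_{n}=\psi_{n}(S)$. Constants never depend on $n$.

For $(z,z')\in\C^{2}$ put $m=(z+z')/2$ and $\rho=|z-z'|^{2}/4$. The Hamiltonian flow of $\rho$ rotates the segment $zz'$ about $m$ at unit speed. A \emph{chord} is a time-one trajectory with both ends on the Lagrangian under consideration. By compactness, our assumption gives:
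\begin{equation}\label{tiny}
\begin{minipage}{0.82\textwidth}
for a chord of $t\rho$ on $\gamma\times\gamma$ with $t\in I$, the four points involved lie on an arc of $\gamma$ whose diameter tends to $0$, uniformly, as $n\to\infty$.
\end{minipage}
\end{equation}

Given a scale $d>0$, put $\beta=\kappa d^{2}/2$ and fix two smooth functions $g,b$ of $\rho$. The first has $0\leqslant g'\leqslant\theta$, equals $\theta\rho$ for $\rho\leqslant2d^{2}$, and equals a constant $\varepsilon\leqslant3\pi d^{2}$ for $\rho\geqslant3d^{2}$. The second has $-\kappa\leqslant b'\leqslant0$, equals $\beta$ near $0$, and vanishes for $\rho\geqslant d^{2}$. For a cut-off function $\chi$ set
\begin{equation}\label{K}
K=\varepsilon-\chi(m)(\varepsilon-g(\rho)),\qquad K^{-}=K-\chi(m)b(\rho).
\end{equation}
For $0\leqslant s\leqslant1$ the slope of $g-sb$ lies in $[0,\pi)$, and it lies in $I$ on the support of $b$.

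\medskip\noindent\textbf{Barcodes.} A filtered complex decomposes into bars. We call it \emph{$\delta$-torsion} if all bars have length at most $\delta$. We shall often use that
\begin{equation}\label{short}
\begin{minipage}{0.82\textwidth}
the bars shorter than $e$ are unchanged when the differential is altered by terms which lower the filtration by at least $e$.
\end{minipage}
\end{equation}

\noindent\textbf{Punctures and bigons.} Let $P$ be a finite set off $\gamma$ which has a point inside $\gamma$. Let $S_{P}$ be $\C\setminus P$, with the area form changed in tiny discs so that each puncture has infinite area around it. Its universal cover $\hat{S}_{P}$ is symplectomorphic to $T^{*}\R$, and $\gamma$ lifts to disjoint properly embedded lines. The cover $Z_{P}$ defined by the loop $\gamma$ is symplectomorphic to $T^{*}S^{1}$, with the closed lift $\tilde{\gamma}$ as zero section. These identifications, and the adapted ones below, come from Moser's argument.

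If $\Gamma$ is one of these lifts and $X$ is a lift of an arc joining two punctures, $CF(\Gamma,X)$ is the complex generated by $\Gamma\cap X$ whose differential counts immersed bigons \cite{dSRS}. A bigon lowers the filtration by its area. When an isotopy removes two intersection points, the complex changes by Gaussian elimination of the vanishing bigon. Corners are rounded and tangencies perturbed without comment.

\medskip\noindent\textbf{Floer homology and sheaves.} We use filtered Floer homology of monotone Lagrangians, with its continuation maps and products \cite{BC,KiS}. Barcodes of degenerate Hamiltonians are defined by approximation.

We also use the Tamarkin category $\mathcal{T}(N)$ of sheaves on $N\times\R$ \cite{GS}. We write $\otimes$ for convolution, $\Lambda$ for its unit, $T_{a}$ for translation of levels, and $\tau_{a}:\mathrm{id}\to T_{a}$, $a\geqslant0$, for the canonical morphism. Stalks at points of $N$, sections, and the enriched morphism object $\HOM$ lie in $\mathcal{T}(\mathrm{pt})$, and we regard them as filtered complexes. The following facts are standard.

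\begin{itemize}
\item[(a)] A Hamiltonian $H$ which is constant outside a compact set acts by a kernel $\Phi_{H}$ microsupported on the graph of its time-one map, with $\Phi_{c}=T_{c}$ for constants. If $H\leqslant H'$ there is a continuation morphism $\Phi_{H}\to\Phi_{H'}$ \cite{GKS}. For $H\geqslant0$, the cone of $\mathrm{id}\to\Phi_{H}$ is killed by $\tau_{\max H}$ and is microsupported over $\operatorname{supp}H$. By Tamarkin's separation theorem \cite{GS} it is additive under sums of Hamiltonians with disjoint supports.
\item[(b)] If $N$ is closed and $\bF$ is the sheaf of the zero section, then $\HOM(\bF,\Phi_{H}\bF)$ computes filtered Floer homology, compatibly with continuation \cite{Vi,GV,KSZ}.
\item[(c)] In either theory, continuation along a monotone family $H_{s}$ is an isomorphism if $\partial_{s}H_{s}$ vanishes near every chord of $H_{s}$.
\item[(d)] If an object has microsupport in $|\xi|\leqslant Y$ over an interval $J$, then restriction from its sections over $J$ to its stalk at an endpoint has a right inverse up to $\tau_{Y|J|}$. This is the microlocal Morse lemma \cite{KS}.
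\end{itemize}

Finally, let $\Lambda_{e}$ be the cone of $T_{-e}\Lambda\to\Lambda$. The group $\Hom(\Lambda,T_{a}\Lambda_{e})$ is $\mathbb{F}_{2}$, in degree zero, for $0\leqslant a<e$, and is zero otherwise. A morphism $F\to G\otimes\Lambda_{e}$ is called a morphism \emph{modulo $T^{e}$}. Such morphisms are composed through a unital product on $\Lambda_{e}$.

\subsection{Three lemmas on sheaves of lines}

In this subsection a \emph{line} is a properly embedded copy of $\R$ in $T^{*}\R=\{(x,\xi)\}$ whose ends are horizontal rays.

\begin{lem}\label{lines}
Each line $\Gamma$ carries a dualizable sheaf $F$ whose stalk $F_{x}$ is the bigon complex of $\Gamma$ with the fibre over $x$. Moreover:

(1) $\HOM(F,F)=\Lambda$, and $\HOM(F,G)=0$ if $G$ belongs to a disjoint line;

(2) if both ends of $\Gamma$ point to the left and $F_{0}$ is $\delta$-torsion, then so is $F_{x}$ for every $x>0$.
\end{lem}

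\begin{proof}
Between vertical tangencies $\Gamma$ is a finite union of graphs of differentials $dh_{i}$. Take the sum of the corresponding half-space sheaves, with the bigon differential, and glue across the tangencies by Gaussian elimination. As $\xi$ is bounded on $\Gamma$, the non-characteristic formula for internal Hom \cite[Proposition 5.4.14]{KS} shows that $F$ is dualizable.

A compactly supported Hamiltonian isotopy takes $\Gamma$ to a graph or to a curve with one vertical tangency. It takes $F$ to the sheaf of a half-space or of a cusp, for which $\HOM(F,F)=\Lambda$ is immediate. For disjoint lines, $\xi$ is bounded away from zero on the microsupport of $F^{\vee}\otimes G$, so its sections vanish by the microlocal Morse lemma.

In (2), the morphism $\tau_{\delta}$ of $F_{[0,\infty)}$ vanishes at $0$, so it lifts to $T_{\delta}F_{(0,\infty)}$. The composite
\[
F\to F_{[0,\infty)}\to T_{\delta}F_{(0,\infty)}\to T_{\delta}F
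\]
is zero for $x<0$ and is $\tau_{\delta}$ for $x>0$. By (1) it is a multiple of $\tau_{\delta}$, and $\tau_{\delta}$ is non-zero far to the left. Hence the composite vanishes.
\end{proof}

The same construction applies to an exact embedded circle in $T^{*}S^{1}$, where it gives the Hamiltonian image of the sheaf of the zero section.

The next definition expresses that two curves run close together. It requires no regularity at the scale in question.

\begin{defn}
Two such sheaves $F,G$ are \emph{$\Delta$-linked modulo $T^{e}$} over an interval $J$ if there are morphisms $u:F\to T_{a_{1}}G$ and $v:G\to T_{a_{2}}F$ over $J$, modulo $T^{e}$ and of opposite degrees, with $a_{1}+a_{2}\leqslant\Delta$ and $\tr(vu)\neq0$.
\end{defn}

Note that a trace is a section of a constant sheaf, so it can be computed at any point of $J$.

\begin{lem}\label{trace}
Let $J=[-4d,4d]$ and $e>\varepsilon+\beta$. Suppose that $F$ and $G$ have microsupport in $|\xi|\leqslant Y$ over $J$, and are $\beta/3$-linked modulo $T^{e}$ there. Let $H\leqslant\varepsilon$ be equal to $\varepsilon$ outside a compact set, and equal to $g-b$ when $\rho\leqslant3d^{2}$ and $m\in[-d,d]\times[-Y-30d,Y+30d]$. Put $\bF=F\boxtimes G$. Then $\tau_{\varepsilon+\beta/2}$ on $\bF$ does not factor through the continuation morphism
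\[
T_{\beta/2}\Phi_{H}\bF\to T_{\varepsilon+\beta/2}\bF.
\]
\end{lem}

\begin{proof}
Suppose that it does. Write the two base coordinates as $x+y$ and $x-y$. The factorization persists when $H$ is increased. So we may replace $H$ by $\varepsilon-\chi(x)(\varepsilon-g+b)$, where $\chi$ is supported in $[-d,d]$, $|\chi'|\leqslant2/d$ and $\chi=1$ near $0$. A further cut-off in $\xi$ can be placed away from all trajectories issuing from the microsupport of $\bF$, and has no effect.

This Hamiltonian preserves $x$, so its kernel acts separately for each $x$. On $x=0$ it is the kernel $\mathcal{K}(y,y')$ of the radial Hamiltonian $g-b$ in one degree of freedom, and it acts on
\[
\mathcal{E}(y)=F(y)\otimes G(-y).
\]
Put $\mathcal{N}(y)=\mathcal{K}(y,-y)$. This has compact support in $y$. The critical levels of $R\Gamma(\mathcal{N})$ come from points which the flow sends to their antipodes. All rotation angles lie in $[0,\pi)$, so the origin is the only such point, and its level is $-\beta$. Therefore
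\begin{equation}\label{vanish}
\Hom\bigl(\Lambda,T_{a}R\Gamma(\mathcal{N})\otimes\Lambda_{e}\bigr)=0\qquad\text{for }a<\beta.
\end{equation}

Restricting the kernel to $y'=-y$ turns the assumed factorization into a morphism $\mathcal{E}(y)\to T_{\beta/2}\mathcal{N}(y)\otimes\mathcal{E}(-y)$. Follow it by
\[
u(-y)\otimes v(y):\ \mathcal{E}(-y)=F(-y)\otimes G(y)\to T_{a_{1}+a_{2}}G(-y)\otimes F(y)\cong T_{a_{1}+a_{2}}\mathcal{E}(y),
\]
and take the trace over $\mathcal{E}$. This gives an element of the group \eqref{vanish} with $a=\beta/2+a_{1}+a_{2}<\beta$, which is thus zero.

On the other hand, continuation maps $\mathcal{N}$ to the skyscraper sheaf $T_{\varepsilon}\Lambda$ at $y=0$. It sends our element to $\tau_{\varepsilon+\beta/2}$ applied to the trace, on $F_{0}\otimes G_{0}$, of $u\otimes v$ followed by the flip. That trace is $\tr(vu)\neq0$. Since $e>\varepsilon+\beta$ the image is non-zero, a contradiction.
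\end{proof}

The third lemma is a pigeonhole principle. For graphs it says that, among many disjoint graphs in a box, two enclose a small area. The point is that it holds for lines with arbitrarily many folds.

\begin{lem}\label{pigeon}
Let $\Gamma_{0},\dots,\Gamma_{M}$ be disjoint lines, each with at most one end pointing to the right. Suppose that they lie in $|\xi|\leqslant Y$ over $J=[x_{1},x_{2}]$, where $x_{1},x_{2}$ are generic, and put $a=2Y|J|$. If $e>2a$ and each stalk $(F_{i})_{x_{2}}$ has a bar longer than $e$, then two of the $F_{i}$ are $a/M$-linked modulo $T^{e/2}$ over $J$.
\end{lem}

\begin{proof}
\emph{Step 1: endomorphisms of trace one.} We claim that $F_{i}$ has an endomorphism $\pi_{i}$ over $(-\infty,x_{2}]$, modulo $T^{e}$, of trace $1$. If $\Gamma_{i}$ has one end on each side, take the identity. Otherwise, project the stalk at $x_{2}$ onto one generator of its long bar. This is an endomorphism modulo $T^{e}$ of trace $1$. By Lemma \ref{lines}(1) there are no global endomorphisms modulo $T^{e}$ of degree one. So the Mayer--Vietoris sequence writes the projection as a sum of two endomorphisms, one extending to the left and one to the right. The second has trace zero, because $F_{i}$ vanishes far to the right. The first is $\pi_{i}$.

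On microstalks $\pi_{i}$ acts by a locally constant \emph{weight} $\Gamma_{i}\cap\{x<x_{2}\}\to\mathbb{F}_{2}$. Computing the trace far to the left shows that exactly one left end of $\Gamma_{i}$ has weight $1$.

\emph{Step 2: a cyclic trace.} For two different lines, the sections of $F_{i}^{\vee}\otimes F_{j}$ over $\R$ vanish. So its stalk at $x$ is the direct sum of its sections $H^{+}(x)$ over $[x,\infty)$ and its sections over $(-\infty,x]$. The stalk is generated by pairs $(p,q)\in\Gamma_{i}\times\Gamma_{j}$ over $x$. By the microlocal Morse lemma, the generators of $H^{+}(x)$ are the pairs for which $\xi(q)-\xi(p)$ has one fixed sign. We write $p<q$ for these, and renumber the lines so that their left ends of weight $1$ increase in this order.

Let $V_{i}=(F_{i})_{x_{1}}$, and let $H_{i}^{+}$ refer to the pair $(F_{i-1},F_{i})$. By duality, the projection of $V_{i-1}^{\vee}\otimes V_{i}$ onto $H_{i}^{+}(x_{1})$ is a cycle of level zero
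\[
\sum u_{i}\otimes v_{i}\ \in\ H_{i}^{+}(x_{1})\otimes(V_{i}^{\vee}\otimes V_{i-1}).
\]
Form
\[
\Theta=\sum\tr\bigl(v_{1}\cdots v_{M}\,\pi_{M}u_{M}\cdots\pi_{1}u_{1}\pi_{0}\bigr)\ \in\ \Hom(\Lambda,\Lambda_{e})=\mathbb{F}_{2}.
\]
Only matrix entries which preserve the level contribute. Hence $\Theta$ is the parity of the number of tuples $p_{0}<\dots<p_{M}$ over $x_{1}$ with $p_{i}\in\Gamma_{i}$ of weight $1$. As $x_{1}$ moves to the left, points appear and disappear in adjacent pairs of equal weight, so this parity is constant. Far to the left there is exactly one tuple. Thus $\Theta=1$.

\emph{Step 3: moving the trace to $x_{2}$.} The $u_{i}$ and $\pi_{i}$ are defined over $J$. By (d) the single factor $v_{1}\cdots v_{M}$ extends over $J$ after applying $\tau_{a}$. So $\tau_{a}\Theta\neq0$ can be computed at $x_{2}$, using the restriction maps $R_{i}:H_{i}^{+}(x_{1})\to H_{i}^{+}(x_{2})$.

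Split the source and target of $R_{i}$ into bars longer than $e/2$ and the rest. Let $\Delta\in[0,\infty]$ be the least drop in level of a non-zero matrix entry between long parts, over all $i$. Then $R_{i}=\tau_{\Delta}R_{i}'+R_{i}''$, where $\tau_{e/2}R_{i}''=0$. Expand $\tau_{a}\Theta$ accordingly. A term containing some $R_{i}''$ is killed by $\tau_{e/2}$, hence is zero since $a+e/2<e$. The remaining term comes from $\Hom(\Lambda,T_{a-M\Delta}\Lambda_{e})$. It is non-zero, so $M\Delta\leqslant a$.

Take an entry with drop $\Delta$. Its source is a cycle modulo $T^{e/2}$, and gives a morphism $u$ from $F_{i-1}$ to a translate of $F_{i}$ over $[x_{1},\infty)$. The coordinate functional of its target is a morphism modulo $T^{e/2}$ in the opposite direction at $x_{2}$, and its composite with $u$ has non-zero trace at level $\Delta$. Split this morphism into a part $v$ extending to the left and a part extending to the right. Far to the right each sheaf has at most one sheet, and the slopes differ, so on a half-line there are morphisms in at most one direction. The second part therefore contributes nothing to the trace, and $u,v$ are as required.
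\end{proof}

\subsection{Strands between two holes}

\begin{prop}\label{strands}
Given $L\geqslant1$ and $\mu>0$, there is $M$ such that the following holds for every $r>0$ and all $n\geqslant n(r)$. Let $P$ be at distance at least $r$ from $\gamma$. Let $\sigma$ be a segment of length at most $Lr$ which joins two points of $P$ and stays at distance at least $r$ from the others, and let $\hat{\sigma}$ be a lift to $\hat{S}_{P}$. Then $CF(\Gamma,\hat{\sigma})$ has a bar longer than $\mu r^{2}$ for at most $M$ lifts $\Gamma$ of $\gamma$.
\end{prop}

\begin{proof}
Let $d=cr$, where $c$ is small in terms of $L$ and $\mu$. Put $J=[-4d,4d]$, $e=\mu r^{2}/2$ and $a=2Lr|J|$, so that $e>2a$ and $e/2>\varepsilon+\beta$. Choose $M_{0}\geqslant3a/\beta$, independent of $r$, and suppose that there are $2M_{0}+2$ such lifts.

Identify $\hat{S}_{P}$ with $T^{*}\R$ so that $\hat{\sigma}$ is the fibre over $0$ and these lifts have horizontal ends. We may take the identification to be an isometry on the box of width $10d$ around $\hat{\sigma}$ which stops $r/2$ short of the punctures. Continuing the box into the punctures, we arrange that over $J$ the lines lie in the box. After a half-turn if necessary, $M_{0}+1$ of them have at most one end on the right. By (d), their stalks at the right end of $J$ have bars longer than $e$. By Lemma \ref{pigeon}, the sheaves of two lifts $\Gamma\neq\Gamma'$ are $\beta/3$-linked modulo $T^{e/2}$.

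The pairs in $\Gamma\times\Gamma'$ at distance at most $4d$ in the flat metric of the cover form a compact set, since no non-trivial deck transformation preserves both lines. Define $K$ and $K^{-}$ on $\hat{S}_{P}\times\hat{S}_{P}$ by \eqref{K} for nearby pairs, and as $\varepsilon$ for all other pairs. Here $\chi$ has compact support away from the punctures, and equals $1$ on the box and near the midpoints of the pairs just mentioned.

Consider the linear family from $K^{-}$ to $K$. A chord on $\Gamma\times\Gamma'$ in the support of $b$ would project to a chord as in \eqref{tiny}. For large $n$ the arc in \eqref{tiny} lies in a disc free of punctures, which would force $\Gamma=\Gamma'$. So by (c), with $\bF$ the sheaf of $\Gamma\times\Gamma'$,
\[
\HOM(\bF,\Phi_{K^{-}}\bF)\cong\HOM(\bF,\Phi_{K}\bF).
\]
As $0\leqslant K\leqslant\varepsilon$, the morphism $\tau_{\varepsilon}$ factors through $\Phi_{K}\bF$, and hence through $\Phi_{K^{-}}\bF$. This contradicts Lemma \ref{trace}.
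\end{proof}

\subsection{A substitute for Green's theorem}

Let $d$ be small. A \emph{cell} is a square meeting $C_{4d}$ whose side is a fixed multiple of $d$; only finitely many will be used for each $d$. Let $s=L_{0}d$, with $L_{0}$ a large constant. In each square of the grid of side $s$ which meets a fixed large disc containing $C$, choose a point at distance at least $\eta s/2$ from $C$. Call the set of these points $P_{d}$. If $L_{0}$ is large, every cell lies well inside a disc free of $P_{d}$.

Each cell is then contained in a \emph{lens}: a Jordan domain of diameter $O(d)$, disjoint from $P_{d}$ and foliated by polygonal arcs, called \emph{leaves}. The leaves have at most ten edges, are vertical in the cell, and all join the same two points of $P_{d}$, called the \emph{poles}. We fix a lens for each cell, and consider any of its lifts to $Z_{P_{d}}$.

Let $z_{0}\in\tilde{\gamma}\cap X_{0}$ and $z\in\tilde{\gamma}\cap X$, where $X_{0},X$ are lifted leaves. One path in $\tilde{\gamma}$ from $z_{0}$ to $z$ closes up, through the lens, to a contractible loop. It projects to the short arc of $\gamma$ between these points, since any other path would wind around a puncture deep inside $C$. Let $w_{z}$ be the winding number function of the planar loop which runs from a fixed pole to $z_{0}$ along $X_{0}$, then along this arc, and back along $X$. It vanishes at the punctures other than the poles. The level of $z$ is
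\[
f(z)=\int_{\C}w_{z}.
\]
With a suitable orientation, a bigon from $z$ to $z'$ has multiplicity function $w_{z}-w_{z'}\geqslant0$. Changing $z_{0}$ changes all levels on all leaves by a common constant, up to $O(d^{2})$.

Individual levels can be very far apart, because of spirals. The next proposition says that this does not happen for the ends of long bars.

\begin{prop}\label{green}
Fix $\mu>0$ and put $\delta=\mu d^{2}$. If $d$ is small and $n\geqslant n(d)$, the finite endpoints of all bars longer than $\delta$ in the complexes $CF(\tilde{\gamma},X)$, as $X$ ranges over the leaves of a lifted lens, lie in an interval of length $O(d^{\alpha})$.
\end{prop}

We first record a crude bound, which will dispose of the smallest scales.

\begin{lem}\label{angle}
For each $r>0$ there is $N(r)$ such that a subarc of $\gamma$ subtends an angle at most $N(r)$ at any point $o\notin\gamma$ whose distance from both of its ends is at least $r$.
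\end{lem}

\begin{proof}
By equicontinuity, boundedly many components of the arc in $B(o,r)$ reach $B(o,r/2)$. Each is a crosscut of the disc, and so subtends at most $2\pi$. The rest of the arc avoids $B(o,r/2)$, and equicontinuity bounds its contribution too.
\end{proof}

The idea of the proof of Proposition \ref{green} is as follows. Generators whose winding number jumps too much between neighbouring holes lie in short bars, by Proposition \ref{strands}. So we may add a penalty for such jumps to the filtration without moving the long bars. Their endpoints are then represented by generators with small penalty, whose winding numbers have small integral.

\begin{proof}[Proof of Proposition \ref{green}]
By continuity it suffices to consider generic leaves, on which all levels are distinct. Choose $z_{0}\in X_{0}$ to be a generator whose level is an endpoint of a bar longer than $\delta$. Let $h$ be such an endpoint for a leaf $X$.

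The set $E=C\cup X\cup X_{0}$ is porous, with a constant depending only on $\eta$. Subdivide the grid dyadically, put $s_{j}=2^{-j}s$, and call a square $Q$ \emph{active} if $3Q$ meets $E$. Let $\mathcal{Q}_{0}$ consist of the active squares of generation $0$, and $\mathcal{Q}_{j}$ of the children of the active squares of generation $j-1$. Write $Q^{+}$ for the parent of $Q$. The squares of $\mathcal{Q}_{j}$ have total area $O(s_{j}^{\alpha})$.

In each $Q\in\mathcal{Q}_{j}$ choose a disc $D_{Q}$ of radius $\eta's_{j}$ whose double misses $E$, where $\eta'>0$ is a constant. These discs have bounded overlap, because their radii are comparable to their distances from $E$. For $j=0$ take $D_{Q}$ in the hole around the puncture of $Q$, so that $w_{z}=O(1)$ on it. We use the generations $j\leqslant j_{*}$, where $j_{*}$ is fixed at the end, and take $n$ so large that $\gamma$ is much closer to $C$ than $\eta's_{j_{*}}$.

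Let $w(Q)$ be the mean of $w$ on $D_{Q}$. Let $\partial_{j}$ count those bigons which cover no disc of generation at most $j$. Since multiplicities are non-negative, $\partial_{j}^{2}=0$, and this complex splits according to the values $w_{z}(Q)$ in generations at most $j$. Call a summand \emph{bad} if $|w_{z}(Q)-w_{z}(Q^{+})|>M$ for some $Q\in\mathcal{Q}_{j}$. Put $\delta_{j}=\mu's_{j}^{2}$, where $\mu'$ is so small that $10\delta_{0}<\delta$ and $10\mu'<\eta'^{2}$.

\emph{Step 1: if $M$ is a large constant, bad summands are $\delta_{j}$-torsion.} Suppose not. Choose $o\in D_{Q}$ and $o'\in D_{Q^{+}}$ so that the segment $\sigma=oo'$ keeps a distance comparable to $s_{j}$ from $P_{d}$, and add $o,o'$ to the punctures. A bigon which covers one of our discs of generation at most $j$ has area greater than $\delta_{j}$. We apply \eqref{short} to the bad summand and also to $z_{0}$. It follows that there is a generator $z$ of the bad summand with the following property. Lift the arc from $z_{0}$ to $z$ to a line $\hat{\gamma}$ in the universal cover, and let $\hat{X}_{0},\hat{X}$ be the lifted leaves through its ends. Then both $CF(\hat{\gamma},\hat{X}_{0})$ and $CF(\hat{\gamma},\hat{X})$ have a bar longer than $\delta_{j}$.

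The two leaves cross $\sigma$ at most $20$ times in all. So the algebraic intersection number of the arc with $\sigma$ exceeds $M-20$ in absolute value, and at least $M-40$ lifts $\hat{\sigma}$ separate $\hat{X}_{0}$ from $\hat{X}$. For each of them $CF(\hat{\gamma},\hat{\sigma})$ has a bar longer than $\delta_{j}$. Indeed, if $\hat{\sigma}$ separates the ends of $\hat{\gamma}$, there is an infinite bar by parity. Otherwise it separates one of $\hat{X}_{0},\hat{X}$ from both ends, and Lemma \ref{lines}(2) applies in a chart where this leaf and $\hat{\sigma}$ are fibres.

No two of these lifts differ by a deck transformation preserving $\hat{\gamma}$. Otherwise a loop in the union of $\sigma$ and the short arc would be homotopic to a non-zero power of $\gamma$, although it has small diameter. Translating, we find $M-40$ lifts of $\gamma$ having a long bar with a single lift of $\sigma$. For large $M$, independent of $j$ and $d$, this contradicts Proposition \ref{strands}.

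\emph{Step 2: the penalty.} For $1\leqslant j\leqslant j_{*}$ set
\[
p_{j}(w)=\lambda\sum_{Q\in\mathcal{Q}_{j}}|Q|\,\bigl(|w(Q)-w(Q^{+})|-M\bigr)_{+},\qquad f_{j}(z)=f(z)+\sum_{i=j}^{j_{*}}p_{i}(w_{z}).
\]
By bounded overlap we can fix a constant $\lambda>0$ with
\[
\sum_{j}|p_{j}(w)-p_{j}(w')|\leqslant\tfrac{1}{2}\|w-w'\|_{L^{1}}.
\]
Then each bigon lowers each $f_{j}$ by at least half its area, so all the $f_{j}$ are filtrations.

We claim that the identity map, from the filtration $f_{j}$ to the filtration $f$, has a filtered inverse up to homotopies which raise levels by at most $3\delta_{j}$. We claim this for the full differential, and for each summand of each $\partial_{k}$ with $k<j$. The claim is trivial for $f_{j_{*}+1}=f$. Assume it for $j+1$. Then, by Step 1, the bad summands of $\partial_{j}$ are $2\delta_{j}$-torsion for $f_{j+1}$. Choose a contraction of each, of square zero, which raises $f_{j+1}$ by at most $2\delta_{j}$. It has the same bound for $f_{j}$, because $p_{j}$ is constant on the summand.

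The remaining terms of the differential lower both filtrations by more than $2\delta_{j}$. The homological perturbation lemma therefore gives a deformation retraction onto a complex spanned by the generators which are not bad. Its inclusion and projection respect both filtrations, and its homotopy raises them by at most $2\delta_{j}$. On that complex $f_{j}=f_{j+1}$. As $2\delta_{j}+3\delta_{j+1}\leqslant3\delta_{j}$, the claim follows. We shall use it for $f_{1}=f+p$, where $p=\sum p_{j}$.

\emph{Step 3: removing short arcs.} Choose a thin polygonal Jordan domain $R$ along one side of $X$, free of punctures, with boundedly many edges and area less than $\delta_{0}$. Since $C$ stays away from the poles, we can arrange that every arc of $\gamma$ which crosses $R$ from $X$ to the opposite side has diameter at least $r_{0}>0$. Here $r_{0}$ depends on $d$, but not on $X$, $j_{*}$ or $n$.

Push $X$ monotonically into $R$, across all arcs of $\tilde{\gamma}$ which return to $X$ without crossing $R$. The resulting arc $X'$ meets $\tilde{\gamma}$ only at points of $X$ where a crossing arc begins. During the isotopy each $w_{z}$ changes in $L^{1}$ no faster than area is swept. At a tangency the two generators concerned have the same winding function, so Gaussian elimination respects both $f$ and $f+p$. We obtain chain maps between $CF(\tilde{\gamma},X)$ and $CF(\tilde{\gamma},X')$ which raise either filtration by at most $2\delta_{0}$. They are inverse up to homotopies which raise it by at most $4\delta_{0}$.

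Consider the composite
\[
\bigl(CF(\tilde{\gamma},X),f\bigr)\to\bigl(CF(\tilde{\gamma},X),f+p\bigr)\to CF(\tilde{\gamma},X')\to\bigl(CF(\tilde{\gamma},X),f\bigr),
\]
where the first map is from Step 2. It is homotopic to the identity, by a homotopy which raises $f$ by at most $7\delta_{0}<\delta$. Since $h$ is an endpoint of a bar longer than $\delta$, it cannot send $\{f\leqslant h\}$ into $\{f<h\}$. Hence some generator $z$ for $X'$ has $f+p\leqslant h+2\delta_{0}$ and $f\geqslant h-2\delta_{0}$. Regarding $z$ again as a point of $X$, we get
\begin{equation}\label{goodgen}
\Bigl|h-\int w_{z}\Bigr|\leqslant3\delta_{0},\qquad p(w_{z})\leqslant5\delta_{0}.
\end{equation}

\emph{Step 4: integration.} Let $U$ be the union of the active squares of generation $j_{*}$. A point outside $U$ lies in a largest inactive square, on which $w_{z}$ is constant. If that square has generation $0$, the constant is $0$. Otherwise we telescope through its ancestors. With \eqref{goodgen} this gives
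\[
\int_{\C\setminus U}|w_{z}|\ \leqslant\ O(M)\sum_{j\geqslant0}s_{j}^{\alpha}+\frac{p(w_{z})}{\lambda}\ =\ O(d^{\alpha}).
\]

Now let $h^{*}$ be a second endpoint, on any leaf, with its own $z^{*}$ and $U^{*}$. Up to $O(1)$, the function $w_{z}-w_{z^{*}}$ is the number of turns of the short arc from $z^{*}$ to $z$. A crosscut of $R$ subtends a bounded angle at every point, since it closes up along $\partial R$ to a Jordan curve. Thus, given a point $o$, we may replace $z$ by whichever end of its crossing arc is at distance at least $r_{0}/2$ from $o$, and similarly for $z^{*}$. Lemma \ref{angle} gives $|w_{z}-w_{z^{*}}|\leqslant N_{0}$ almost everywhere, with $N_{0}$ independent of $j_{*}$ and $n$. Hence
\[
|h-h^{*}|\leqslant O(d^{\alpha})+N_{0}|U\cup U^{*}|=O(d^{\alpha})+O(N_{0}s_{j_{*}}^{\alpha}).
\]
It remains to choose $j_{*}$ large in terms of $d$, and then $n$ large.
\end{proof}

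\subsection{A long bar away from level zero}

Take $\chi$ in \eqref{K} equal to $1$ on $C_{3d}$ and supported in $C_{4d}$, with $|\nabla\chi|=O(1/d)$. Pull $K$ back to $Z_{P}\times Z_{P}$, and cut it off far from $\tilde{\gamma}\times\tilde{\gamma}$. On this cover we define $K^{-}$ by subtracting $\chi b$ only on the tube around the diagonal of $Z_{P}$. Let $F$ be the sheaf of $\tilde{\gamma}$, put $\bF=F\boxtimes F$, and set
\[
W_{P}=\operatorname{Cone}\bigl(\HOM(\bF,\Phi_{K^{-}}\bF)\to\HOM(\bF,\Phi_{K}\bF)\bigr).
\]

\begin{prop}\label{exist}
There is $c>0$ such that, for all small $d$ and $n\geqslant n(d)$, $W_{P_{d}}$ has a bar of length $\beta$ at distance at least $c$ from level $0$.
\end{prop}

\begin{proof}
The torus $\gamma\times\gamma\subset\C^{2}$ is monotone. Give it a rank one local system over $\mathbb{F}_{4}$ whose holonomies $\zeta_{1},\zeta_{2}$ along the two factors are different. Let $HF(H)$ be its filtered Floer homology with itself. The barcode is periodic with period $A$. Hamiltonians are tacitly cut off outside a very large ball.

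\emph{Step 1: comparison of $W_{P}$ with $HF(\theta\rho)$.} Suppose only that $P$ is at distance at least $100d$ from $C$. By \eqref{tiny} and (c), continuation from $\theta\rho-\beta$ to $\theta\rho-b$ is an isomorphism. So the cone of $HF(\theta\rho-b)\to HF(\theta\rho)$ is the cone of the shift by $\beta$. A finite bar of length $\ell$ in $HF(\theta\rho)$ thus gives two bars of length $\min(\ell,\beta)$ in the cone, one adjacent to each of its endpoints.

The cone of $HF(g-b)\to HF(g)$ is the same. This is the locality argument of Varolgunes \cite{Va}. The four Hamiltonians form a square of monotone continuation maps, and $\rho$ is conserved by all of them. Each chord lies where $g=\theta\rho$ or where $b=0$. After compatible small perturbations, the constant continuation strips therefore make the action-preserving part of the total differential acyclic. So the total complex is acyclic in every action window. By (c), we may further replace $g-b$ and $g$ by the Hamiltonians \eqref{K} on $\C^{2}$.

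These are constant whenever either coordinate is within $50d$ of $P$. Use the standard complex structure there. By the open mapping theorem, a strip which comes close to a puncture in either coordinate covers a disc of radius $50d$, and has energy much greater than $\beta$. The cone is $\beta$-torsion, so by \eqref{short} its bars can be computed in $S_{P}\times S_{P}$.

There the complex splits according to the homotopy classes of chords. By \eqref{tiny} and (c) only the trivial class contributes to the cone, and this class is computed in $Z_{P}\times Z_{P}$. For the same reason, only the part of $\chi b$ near the diagonal of $Z_{P}$ matters. The local system now has no effect, as the two sides of a strip carry the same holonomy. In conclusion, the barcode of the cone of the shift by $\beta$ on $HF(\theta\rho)$ consists of the translates by $A\mathbb{Z}$ of the barcode of $W_{P}$.

\emph{Step 2: some bar of $HF(\theta\rho)$ is long.} Let $P$ be a single point inside $C$, and fix a small scale $d_{0}$, with corresponding $\beta_{0}$. Choose a chart in which a ray from $P$ is a fibre, and which is Euclidean on a box around the part of the ray meeting $C$. By (c) we may enlarge $\chi$ to be $1$ on this box. The ray crosses $\gamma$ an odd number of times, so the identity of $F$ has trace $1$, and $F$ is $0$-linked to itself. If $W_{P}$ were $\beta_{0}/2$-torsion, the morphism $\bF\to T_{\beta_{0}/2}\Phi_{K}\bF$ would lift to $T_{\beta_{0}/2}\Phi_{K^{-}}\bF$, contrary to Lemma \ref{trace}. By Step 1, $HF(\theta\rho)$ has a bar of length at least $\beta_{0}/2$.

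\emph{Step 3: all bars are uniformly shorter than $A$.} First take the round circle $S$, of radius $r_{1}$. On $S\times S$ the function $\rho$ is Morse--Bott, with minimum $0$ on the diagonal and maximum $r_{1}^{2}$ on the antidiagonal. For small $t>0$, the Floer complex of $t\rho$ is the pearl complex \cite{BC}. There are two families of Maslov two discs, both of area $A$, and each boundary meets the antidiagonal once. So the differential of the antidiagonal circle is $(\zeta_{1}+\zeta_{2})T^{A}$ times the unit. Since $\zeta_{1}+\zeta_{2}\neq0$, the unit maps to zero in the Floer homology of $t\rho+a$, at level zero, as soon as $a>A-tr_{1}^{2}$.

The maps $\psi_{n}^{-1}$ are equicontinuous and have a common compact support. Hence, for a small $t>0$ independent of $n$,
\[
\kappa\rho\circ(\psi_{n}\times\psi_{n})\ \geqslant\ t(\rho-r_{1}^{2}/2).
\]
So for $\gamma$ the unit maps to zero in $HF(\kappa\rho+A-c_{0})$, where $c_{0}=tr_{1}^{2}/3$. Continuation from $(\theta-\kappa)\rho$ to $\theta\rho+A-c_{0}$ is multiplication by this element, and so vanishes. On the other hand, by \eqref{tiny} and (c), continuation from $(\theta-\kappa)\rho$ to $\theta\rho$ is invertible up to a shift which tends to $0$ as $n\to\infty$. Thus for large $n$ every bar of $HF(\theta\rho)$ has length at most $A-c_{0}/2$.

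By Steps 2 and 3, some bar has length between $\beta_{0}/2$ and $A-c_{0}/2$. One of its endpoints is at distance at least $\min(\beta_{0},c_{0})/4$ from $A\mathbb{Z}$. Now apply Step 1 with $P=P_{d}$ and $d$ small.
\end{proof}

\subsection{Proof of the main theorem}

We cut $W_{P_{d}}$ into pieces, each located in a cell. Such a piece is built from four stalks of $F$, so its long bars can occur only at alternating sums of four levels from Proposition \ref{green}. These sums are close to zero.

\begin{proof}[Proof of Theorem \ref{main}]
Write $\chi=\chi_{1}+\dots+\chi_{N}$, where each $\chi_{k}\geqslant0$ has gradient $O(1/d)$ and is a sum of bumps with supports of diameter $O(d)$. Pass from $K^{-}$ to $K$ by adding the functions $\chi_{k}b$ one at a time. The intermediate flows preserve $\rho$ and move $m$ by $O(d)$. So we can take $N$ independent of $d$, with the bumps of each $\chi_{k}$ so far apart that their supports sweep out disjoint sets.

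By (a), $W=W_{P_{d}}$ is then an $N$-step extension of direct sums of objects
\[
W'=\HOM(\bF,\mathcal{K}\circ\bF).
\]
Here $\mathcal{K}$ is a $\beta$-torsion kernel whose microsupport has all four points in one lifted cell. Put $\delta=\beta/(10N)$. Take $d$ small and then $n$ large, so that Propositions \ref{green} and \ref{exist} apply. Let $B$ be the bar given by the latter.

Fix one of the $W'$. Choose an identification of $Z_{P_{d}}$ with $T^{*}S^{1}$ in which $\tilde{\gamma}$ is exact, the cell is mapped isometrically onto a square centred on the zero section, and the leaves of its lens are the fibres over an interval $J$. On any compact set this change of chart is Hamiltonian, so it does not alter $W'$.

If both ends of the lifted lens lie on the same side of $\tilde{\gamma}$, a preliminary modification is needed. We truncate one end beyond all its intersections with $\tilde{\gamma}$, and continue it by a very thin band which crosses the long arc of $\tilde{\gamma}$ once and runs to the other end of the cylinder. This adds one generator to each stalk, with level almost constant in $x$. By making the band enclose a large area, we put this level as far from all the others as we wish. The short bars are unaffected, by \eqref{short}.

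In this chart $\mathcal{K}$ is supported over $J^{4}$, and at levels $O(d^{2})$, since this bounds the actions of trajectories in the cell. By dualizability, $W'$ is the complex of sections over $J^{4}$ of a sheaf with stalks
\[
F_{x_{1}}^{\vee}\otimes F_{x_{2}}^{\vee}\otimes F_{x_{3}}\otimes F_{x_{4}}\otimes\mathcal{K}_{(x_{1},x_{2},x_{3},x_{4})}.
\]
Decompose each $F_{x_{i}}$ into bars. A term containing a bar of length at most $\delta$ is killed by $\tau_{\delta}$. Any other term is supported within $O(d^{2})$ of the levels $h_{3}+h_{4}-h_{1}-h_{2}$, where the $h_{i}$ are endpoints of long bars. By Proposition \ref{green} these levels are $O(d^{\alpha})$, unless the added generator occurs with non-zero total coefficient, in which case they are arbitrarily large. For small $d$, none of these terms meets the levels of $B$.

Thus $\tau_{\delta}$ vanishes on the cohomology of every stalk at these levels. As $J^{4}$ has dimension four, the hypercohomology spectral sequence shows that $\tau_{5\delta}$ vanishes on the cohomology of $W'$ there. Hence $\tau_{5N\delta}=\tau_{\beta/2}$ vanishes on that of $W$. But $B$ has length $\beta$. This contradiction shows that $C$ inscribes a rectangle with angle in $I$, and $I$ was arbitrary.
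\end{proof}

\begin{rem}
Porous curves need not be Liouville regular. The spiral bands
\[
\{(1+u2^{-t})e^{2\pi it}:\ 0\leqslant t\leqslant N,\ 1\leqslant u\leqslant3/2\}
\]
have boundaries which are porous uniformly in $N$. Attach them by straight stems to a side of a square, the $k$-th one scaled by $10^{-k}$, with $N=k!$, and placed at distance $2^{-k}$ from a fixed point. The boundary of the union is a porous Jordan curve, of infinite $p$-variation for every $p$. It has smooth arcs with diameters tending to $0$ along which $|\int y\,dx|\to\infty$. On a smooth arc, Green's theorem forces a uniform limit of primitives along simple approximations to be the usual primitive. So no such limit exists on the whole curve.
\end{rem}

\begin{rem}
Porosity supplies the holes which distinguish the lifts in Proposition \ref{strands}. The interval $I$ supplies the room $\beta>0$ between $K^{-}$ and $K$. We do not know how to dispense with either.
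\end{rem}

\section{Applications}

We close with two consequences of Theorem \ref{main}.

\subsection{Squares up to a small linear distortion}

\begin{thm}
Let $C$ be a porous Jordan curve. Every neighbourhood of the identity in $SL_{2}(\R)$ contains a map $L$ such that $L(C)$ inscribes a square.
\end{thm}

\begin{proof}
By Theorem \ref{main}, $C$ inscribes a rectangle whose ratio of sides $q$ is as close to $1$ as we wish. Let $L$ multiply the directions of its two sides by $q^{-1/2}$ and $q^{1/2}$.
\end{proof}

\subsection{The size of a curve which omits an interval of shapes}

\begin{thm}
Let $C$ be any Jordan curve which inscribes no $\theta$-rectangle for $\theta$ in some open interval. Then $C$ has Lebesgue measure zero and Assouad dimension two.
\end{thm}

\begin{proof}
A planar set of positive measure contains a similar copy of every finite set, by the Lebesgue density theorem. So $C$ has measure zero. A planar set is porous exactly when its Assouad dimension is less than two \cite{Lu}, and $C$ is not porous by Theorem \ref{main}.
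\end{proof}

\end{document}
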